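# Sharp quantitative volume space form rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be closed with $\mathrm{Ric}\ge (n-1)H$ and bounded diameter. Suppose that the $\rho$-balls in its local universal covers have relative volume deficit at most $\epsilon$. We prove that if $\epsilon\le c\rho^4$, then $M$ carries a metric of constant curvature $H$ whose distance function differs from the given one by at most $C\epsilon/\rho^2$. The rate is optimal, and so is the threshold when $n\ge4$. This proves the conjecture of Chen, Rong and Xu in sharp form, with no upper Ricci bound and no non-collapsing assumption. It also gives the optimal, linear, rate in Colding's volume sphere theorem.

## 1. Introduction

Let $V_\kappa(r)$ be the volume of an $r$-ball in the simply connected $n$-dimensional space form of curvature $\kappa$, where $n\ge2$. For $x\in M$, let $x^*$ be a lift of $x$ to the Riemannian universal cover of $B(x,\rho)$. For $\epsilon>0$, a closed connected manifold $(M^n,g)$ *satisfies* $\mathrm V(\kappa,\rho,\epsilon)$ if
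$$\mathrm{Ric}\ge (n-1)\kappa,\qquad \operatorname{vol}B(x^*,\rho)\ge(1-\epsilon)V_\kappa(\rho)\quad\text{for all }x\in M .$$
By Bishop–Gromov, this condition passes to smaller $\rho$.

Chen, Rong and Xu conjectured the following [CRX2, Conjecture 0.2]. If $H\in\{1,0,-1\}$, $\operatorname{diam}M\le D$, and $\mathrm V(H,\rho,\epsilon)$ holds with $\epsilon<\epsilon(n,\rho,D)$, then $M$ is diffeomorphic and $\Psi(\epsilon|n,\rho,D)$-close to a space form of curvature $H$. Here $\Psi\to0$ as $\epsilon\to0$.

### Previous results

- The conjecture was proved under a non-collapsing assumption in [CRX1], and under an upper Ricci bound in [CRX2, Theorem D]. Both proofs use compactness and give neither a threshold nor a rate. The general case is listed as open in [HRW, Conjecture 3.6].
- Ricci flow smoothing under covering hypotheses was developed in [HKRX, HW], using pseudolocality [P, TW]. J. Wang [W] reports further smoothing work of Cheng, Xu and Zhang, which I have not seen. Such results may well yield the qualitative conjecture.
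- If $\mathrm{Ric}\ge n-1$ and $\operatorname{vol}M\ge(1-\epsilon)\operatorname{vol}S^n$, then $M$ is Gromov–Hausdorff close to $S^n$ [Co] and diffeomorphic to it [CC2]. The best rate I know is Aubry's $C\epsilon^{\beta(n)}$ [A], which also covers quotients of bounded order. Its proof passes through an estimate with exponent $1/(384(n+1)^3)$.

### New results

**Theorem A.** Let $H\in\{1,0,-1\}$ and $D\ge1$. There are $c,C>0$, depending only on $n$ and $D$, and only on $n$ if $H=1$, with the following property. Suppose $(M^n,g)$ satisfies $\mathrm V(H,\rho,\epsilon)$ with
$$0<\rho\le1,\qquad \operatorname{diam}M\le D,\qquad \epsilon\le c\rho^4 .$$
Then $M$ carries a smooth metric $g_H$ of constant curvature $H$ such that
$$|d_g-d_{g_H}|\le \frac{C\epsilon}{\rho^{2}},\qquad \Big|\log\frac{d_{g_H}}{d_g}\Big|\le C\epsilon\Big(\frac1{\rho^{2}}+\log_+\frac{\rho}{d_g}\Big).$$
If $H=0$, then $g$ itself is flat. If $n\le3$, it suffices that $\epsilon\le c\rho^2$.

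**Corollary B.** If $M^n$ is closed, $\mathrm{Ric}\ge n-1$ and $\operatorname{vol}M\ge(1-\epsilon)\operatorname{vol}S^n$ with $\epsilon\le c(n)$, then
$$d_{GH}(M,S^n)\le C(n)\,\epsilon .$$
The approximation is given by a diffeomorphism that is bi-Hölder with exponent $1-C(n)\epsilon$ and constant $1+C(n)\epsilon$.

Both follow from a sharp smoothing theorem. Put $E=\mathrm{Ric}-(n-1)\kappa g$. Let $Z$ be the curvature tensor minus the tensor of constant curvature $\kappa$.

**Theorem C.** There are $\alpha,\epsilon_0,C>0$, depending only on $n$, with the following property. If $(M,g)$ satisfies $\mathrm V(\kappa,\rho,\epsilon)$ with $|\kappa|\rho^2\le1$ and $\epsilon\le\epsilon_0$, then the flow $\partial_tg=-2E$ starting at $g$ exists on $[0,\alpha\rho^2]$, and
$$|E|\le \frac{C\epsilon}{t},\qquad |Z|\le \frac{C\sqrt\epsilon}{t},\qquad |d_{g(t)}-d_g|\le C\epsilon\,(d_g+\sqrt t).$$

### Optimality

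*The rate.* For small $\eta$, the sphere of radius $1-\eta$ satisfies $\mathrm V(1,\rho,C\eta\rho^2)$. A manifold of constant curvature $1$ has diameter $\pi$ or at most $\pi/2$. Its Gromov–Hausdorff distance from this sphere is therefore at least $\pi\eta/2$. So the rates $\epsilon/\rho^2$ in Theorem A and $\epsilon$ in Corollary B are optimal. For $H=-1$ and $n\ge3$, dilate a closed hyperbolic manifold by $1+\eta$ and use Mostow rigidity.

*The threshold.* Small balls have volume $\omega_nr^n\big(1-\frac{\mathrm{scal}}{6(n+2)}r^2+O(r^4)\big)$. Hence every closed manifold with $\mathrm{Ric}=(n-1)H$ satisfies $\mathrm V(H,\rho,C_M\rho^4)$ for small $\rho$. For $n\ge4$, take Einstein metrics on $S^2\times S^{n-2}$, on $K3\times T^{n-4}$, and on a product of two closed hyperbolic manifolds. None is diffeomorphic to a space form, so the order $\rho^4$ is optimal. These examples also show that $\sqrt\epsilon$ is optimal in Theorem C.

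### Method

We linearize the Bochner formula for the initial distance function around the smoothed metric. A second difference over three nearly collinear base points then bounds $E(e,e)$ by the drop of the Bishop–Gromov ratio at a single scale. These drops are summable over scales, so no logarithm is lost.

The second difference is a form of the cone-splitting idea (see [CJN]). The normalized flow is that of [TW]. The volume count in Lemma 1 is in the spirit of [Ho], and integral closeness along the flow, as in Lemma 2, appears in [LNN]. Section 6 follows ideas of [Hu, Y]. Perelman's pseudolocality theorem is not used.

## 2. Set-up

In Sections 2–5 we scale so that $\rho=1$ and $|\kappa|\le1$. Constants $C$ depend only on $n$. The small number $\alpha=\alpha(n)$ is fixed at the end of Section 4, and until then constants do not depend on it. We write $d_t$, $B_t$, $dV_t$ for the distance, balls and volume of $g(t)$.

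Put $S=\operatorname{tr}E$ and $\mathrm{Rm}(E)_{ij}=R_{ikjl}E^{kl}$. The standard evolution equations are
$$\partial_tE=\Delta E+2\mathrm{Rm}(E)-2E^2,\qquad \partial_tS=\Delta S+2|E|^2+2(n-1)\kappa S,\tag{1}$$
together with $\partial_tZ=\Delta Z+Z*Z+\kappa*Z$ and $\partial_t\,dV=-S\,dV$. Thus $S\ge0$, and $dV_t$ is non-increasing.

**Standing assumption for Sections 2–4.** We have $\epsilon\le\alpha$, the flow exists on $[0,T]$ with $T\le\alpha$, and $t|Z|\le\alpha$ there.

Define
$$a=\sup t|E|,\qquad b=\sup t|Z|,\qquad \delta=a+b^2+\epsilon\le C\alpha,$$
$$\ell=\log(1/\delta),\qquad N=8n+16,\qquad s=\delta^N .$$
Our first aim is to prove $\delta\le C\epsilon$.

Shi's estimates [Sh] and the Bernstein estimates for the equations above give
$$|\nabla^kE|\le C_k\,a\,t^{-1-k/2},\qquad |\nabla^kZ|\le C_k\,b\,t^{-1-k/2}.\tag{2}$$
Since $|\mathrm{Rm}|\le C\alpha/t$, the Hamilton–Perelman estimate [P, Lemma 8.3(b)] gives
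$$\partial_td_t\ge-C\sqrt{\alpha/t}-C|\kappa|d_t\tag{3}$$
wherever distances are realized by geodesics in a compact region.

### The deficit at one scale

By Bishop–Gromov, the area ratio $\vartheta_x(r)=\frac{d}{dr}\operatorname{vol}B(x^*,r)/V_\kappa'(r)$ is non-increasing, with $\vartheta_x(0+)=1$. Integrating over $[1/2,1]$ gives $1-\vartheta_x(1/2)\le C\epsilon$. So the measure $\nu_x=-d\vartheta_x$ on $(0,5\sqrt T)$ has mass at most $C\epsilon$. Put
$$w(x,r)=\int (u/r)^ne^{-u/r}\,d\nu_x(u).$$
Then
$$w(x,r)\le C\epsilon,\qquad \int_0^\infty w(x,r)\,\frac{dr}r\le C\epsilon.\tag{4}$$

### Charts

Let $K=10\cdot5^n$ and $L=10^4K$. Let $U_r(y)$ denote a Euclidean ball, and put $U_r=U_r(0)$. The *chart at* $(x,t_0)\in M\times(0,T]$ is the local diffeomorphism
$$\Pi:U_L\to M,\qquad \Pi(y)=\exp_x^{g(t_0)}(\sqrt{t_0}\,y).$$
In a chart, $g(t)$ means $t_0^{-1}\Pi^*g(t_0t)$ for $0\le t\le1$, $\kappa$ means $\kappa t_0$, and $d_t$ is the length metric on $U_L$. Formulas (1)–(3) are unchanged. Put
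$$\bar g=g(1),\qquad h_t=g(t)-\bar g,\qquad h=h_0,\qquad \theta=\delta^{1/4}+t_0^{1/2}\le C\alpha^{1/4}.$$
The coordinates are normal for $\bar g$, so (2) gives
$$\|\bar g-g_{\rm euc}\|_{C^k}\le C_k\theta^2,\qquad |\bar g-g_{\rm euc}|\le C\theta^2|y|^2.\tag{5}$$
Integrating (2) in time gives, for $0<t\le1$,
$$t^{C\alpha}\bar g\le g(t)\le t^{-C\alpha}\bar g,\qquad |\Gamma(g(t))|\le Ct^{-1/2-C\alpha},\tag{6}$$
where $\Gamma$ denotes the Christoffel symbols. For $s\le t\le1$ the metrics are uniformly equivalent, because $\delta\ell$ is small. In this range,
$$|h_t|\le Ca\log\tfrac1t,\qquad |\partial^kh_t|\le Cat^{-k/2}\ \ (k=1,2),\qquad |\partial^kE|\le Cat^{-1-k/2}\ \ (k\le2).\tag{7}$$

## 3. Rough comparison with the initial metric

**Lemma 1.** The following hold in every chart, for $y\in U_{L/2}$ and $0\le t\le1$.

(a) For $r\le1000$, the closed ball $\bar B_t(y,r)$ lies in $U_{K(2r+1)}(y)$. In particular, it is compact.

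(b) If $d_t(y,z)\le100$, then $d_0(y,z)\le d_t(y,z)+\sqrt t$.

(c) If $d_0(y,z)\le\sqrt t$, then $d_t(y,z)\le K\sqrt t$.

(d) For $p\in U_4$, the ball $B_0(p,5)$ is isometric, as a pointed Riemannian manifold, to the rescaled ball $B((\Pi p)^*,5\sqrt{t_0})$.

*Proof.* Call $t_0$ *good* if, in every chart at time $t_0$ and for every $t\in[0,1]$, curves from $0$ of $g(t)$-length at most $1$ stay in $U_K$. All sufficiently small times are good, because the flow is smooth.

Suppose that $\tau t_0$ is good, with $0<\tau\le1$. We claim that, in a chart at time $t_0$:

$(*)$ For $t\le\tau$, a curve from $y\in U_{L-3K}$ of $g(t)$-length at most $\sqrt\tau$ stays in $B_\tau(y,K\sqrt\tau)$.

To see this, project the curve to $M$ and lift it to the chart at $(\Pi y,\tau t_0)$. The lift stays in $U_K$. The map $\exp_y^{g(\tau)}(\sqrt\tau\,\cdot):U_K\to U_L$ is defined by (6). By uniqueness of lifts, it sends the lift to the original curve. This proves $(*)$.

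Now assume that $t_0/4$ is good. By (5) and (6), $B_{1/4}(y,K/2)\subset U_K(y)$. Cutting curves into pieces of length $1/2$ and using $(*)$ proves (a) for $t\le1/4$. For $t\ge1/4$, (a) follows from (6). Then (3) gives (b).

Let $z\in\bar B_0(0,2)$. By (b), $U_1(z)\subset B_0(0,5)$. Also $\operatorname{vol}_0U_1(z)\ge\operatorname{vol}_1U_1(z)\ge\omega_n/2$, while Bishop's inequality gives $\operatorname{vol}_0B_0(0,5)\le2\cdot5^n\omega_n$. So at most $4\cdot5^n$ of the balls $U_1(z)$ can be disjoint. Since $\bar B_0(0,2)$ is connected, it lies in $U_K$. By (b), $\bar B_t(0,1)\subset\bar B_0(0,2)$, so $t_0$ is good.

By induction all times are good. This proves (a) and (b), and $(*)$ gives (c).

For (d), estimate (3) on $M$ shows that $\Pi(U_L)$ has initial diameter at most $C\sqrt{t_0}<1$. Since $U_L$ is simply connected, $\Pi$ lifts to a local isometry $j$ into the rescaled universal cover of $B(\Pi p,1)$. Write $p^*=j(p)$. By (a) we can lift geodesics, so $j(B_0(p,r))=B(p^*,r)$ for $r\le7$.

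Suppose that $j(y)=j(z)$ for distinct $y,z\in B_0(p,5)$. Follow $\bar g$-geodesics from $y$ and $z$ that have the same image. This shows that every point of $B_1(y,1)$ has the same image as a different point of $B_1(z,1)$. Both balls lie in $B_0(p,7)$, so
$$\operatorname{vol}B(p^*,7)\le \operatorname{vol}_0B_0(p,7)-\tfrac12\operatorname{vol}_0B_1(y,1)\le V_\kappa(7)-\omega_n/4 .$$
This contradicts $\operatorname{vol}B(p^*,7)\ge(1-\epsilon)V_\kappa(7)$. So $j$ is injective on $B_0(p,5)$. ∎

By (d), $\operatorname{vol}B(x^*,r)$ is continuous in $x$ for $r<5\sqrt T$. Hence $w$ is a Borel function.

Let $\Lambda_t=|g(t)|+|g(t)^{-1}|$, with Euclidean norms.

**Lemma 2.** In every chart, let $\mathcal B=\{y\in U_{L/2}:|g(0)-g(s)|>\delta^2\}$. Then
$$\int_{\mathcal B}\Lambda_0^{n+2}\,dy\le C\delta^{2n+2},\qquad |h|\le C\delta\ell\ \text{ on }U_{L/2}\setminus\mathcal B.\tag{8}$$
On $U_4\times U_4$ we have
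$$|d_0-d_s|\le C\delta^2,\qquad |d_0-d_1|\le C\delta\ell.\tag{9}$$

*Proof.* Take a cutoff $\zeta$ supported in $U_L$ and equal to $1$ on $U_{L/2}$. Put $J(t)=1+\int S\zeta^8\,dV_t$. By (6), $|\Delta\zeta^8|\le Ct^{-1/2-C\alpha}\zeta^6$. Since $0\le S\le C\alpha/t$, Hölder's inequality gives $\int S\zeta^6dV_t\le Ct^{-1/4-C\alpha}J$. Therefore
$$\begin{aligned}J'&=\int\Big[\big(2|E|^2-S^2+2(n-1)\kappa S\big)\zeta^8+S\Delta\zeta^8\Big]dV_t\\&\ge2\int|E|^2\zeta^8dV_t-\Big(\frac1{8t}+Ct^{-7/8}\Big)J .\end{aligned}$$
Multiply by the integrating factor, and use $J(1)\le C$ and $dV_t\ge dy/2$. This gives
$$\int_0^1t^{1/8}\int_{U_{L/2}}|E|^2\,dy\,dt\le C .$$

Let $Y_t$ be either $g(t)$ or $\Lambda_t^{n+2}$. By (6), $|\partial_tY|\le Ct^{-1/16}|E|$. Cauchy–Schwarz then gives $\|Y_0-Y_t\|_{L^2(U_{L/2})}\le Ct^{1/4}$. Hence $\|\Lambda_0^{n+2}\|_{L^2}\le C$ and $|\mathcal B|^{1/2}\le Cs^{1/4}\delta^{-2}=C\delta^{2n+2}$. Together with (7), this proves (8).

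Let $y,z\in U_4$. Lemma 1(b) gives $d_0(y,z)\le d_s(y,z)+\sqrt s\le10$.

For the reverse inequality, note that a $g(0)$-unit vector has $g(s)$-length at most $1+C\delta^2+CF$, where $F=\Lambda_0^{1/2}\mathbf 1_{\mathcal B}$. By Lemma 1(d), the balls $A_1=B_0(y,\delta^2)$ and $A_2=B_0(z,\delta^2)$ have volume at least $\delta^{2n}/C$. The segment inequality [CC1, Theorem 2.11] for $g(0)$ states that
$$\int_{A_1\times A_2}\int_{\gamma_{y'z'}}F\le C(\operatorname{vol}_0A_1+\operatorname{vol}_0A_2)\int_{B_0(y,30)}F\,dV_0 ,$$
where $\gamma_{y'z'}$ is a minimizing geodesic from $y'$ to $z'$. By (8), some pair $(y',z')$ has $\int_{\gamma_{y'z'}}F\le C\delta^2$. For this pair, $d_s(y',z')\le d_0(y',z')+C\delta^2$.

Applying Lemma 1(c) along subdivided geodesics gives $d_s(y,y')+d_s(z,z')\le C\delta^2$. This proves the first part of (9). The second part follows from (7). ∎

## 4. The linear estimate

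Fix a chart. For a tensor field $Y$, put
$$\|Y\|_{-k}=\sup\Big\{\Big|\int\langle Y,\psi\rangle\,dy\Big|:\ \psi\in C_c^\infty(U_2),\ \|\psi\|_{C^k}\le1\Big\}.$$
Let $\mathcal L$ be the linearization at $\bar g$ of $g\mapsto\mathrm{Ric}(g)-(n-1)\kappa g$. Define
$$\mu=E(1)+\mathcal Lh .$$

**Lemma 3.** For $\delta^{1/2}\le t\le1$ we have $\|\mu\|_{-4}+\|E(t)\|_{-4}\le C(a+\delta^{5/4})$. Moreover, $\|\mu-E(\delta^{1/2})\|_{-4}\le C\delta^{5/4}$.

*Proof.* For $s\le t\le1$, Taylor expansion and (7) give the pointwise estimate
$$E(t)=E(1)+\mathcal Lh_t+O(\delta^2\ell/t).$$
Integrating by parts gives $\|E(t)\|_{-2}\le Ca(1+\log\frac1t)+C\delta^2\ell/t$. By (8), $\|g(0)-g(s)\|_{L^1(U_2)}\le C\delta^2$. Therefore
$$\|h-h_t\|_{-2}\le C\delta^2+2\int_s^t\|E\|_{-2}\le C(a\sqrt t+\delta^2\ell^2).$$
It follows that $\|\mu-E(t)\|_{-4}\le C(a\sqrt t+\delta^2\ell^2/t)$. Both claims follow, since $|E(1)|\le Ca$. ∎

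### Distance functions

Let $\mathrm{sn}$ solve $\mathrm{sn}''=-\kappa\,\mathrm{sn}$ with $\mathrm{sn}(0)=0$ and $\mathrm{sn}'(0)=1$. For a metric $g$ and a function $f$, put
$$P=|df|^2-2f+\kappa f^2,\qquad Q=\nabla^2f-(1-\kappa f)g,\qquad \Sigma=-\operatorname{tr}Q .$$
For every smooth pair $(g,f)$, the Bochner formula reads
$$E(\nabla f,\nabla f)+|Q|^2=\tfrac12\Delta P+(1-\kappa f)\Sigma+\langle\nabla f,\nabla\Sigma\rangle.\tag{10}$$
The weak form of $\int\Sigma\psi\,dV_g$ is
$$\Phi(g,f;\psi)=\int\big(n(1-\kappa f)\psi+\langle df,d\psi\rangle_g\big)\,dV_g .$$

For $p\in U_1$, define
$$f=\int_0^{d_0(p,\cdot)}\mathrm{sn},\qquad \bar f=\int_0^{d_1(p,\cdot)}\mathrm{sn}.$$
Then $P=0$ for $(\bar g,\bar f)$, and $P=0$ almost everywhere for $(g(0),f)$.

By Laplacian comparison, $\Phi(g(0),f;\psi)=\int\psi\,d\sigma_p$ for a nonnegative measure $\sigma_p$ on $B_0(p,5)$. This ball contains $U_3$, by (9). Let $\psi$ be a compactly supported function of $r=d_0(p,\cdot)$. Lemma 1(d) and the coarea formula give, in rescaled units,
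$$\int\psi\,d\sigma_p=n\omega_n\int(\mathrm{sn}^n\psi)'\,\vartheta_{\Pi p}\,dr=n\omega_n\int\mathrm{sn}^n\psi\,d\nu_{\Pi p}.\tag{11}$$
In particular, $\sigma_p(U_3)\le C\epsilon$.

The function $\bar f$ is smooth on $U_3$. Write $X=\bar\nabla\bar f$, $Q_p=Q(\bar g,\bar f)$ and $\bar\Sigma=-\operatorname{tr}Q_p$.

Use $\bar g$-normal coordinates $z$ at $p$, and let $k=\bar g-g_\kappa$, where $g_\kappa$ is the model metric in normal coordinates. The Jacobi equation and (2) give $\|k\|_{C^j}\le C_jb$. The Taylor expansion of $k$ begins with $-\frac13Z_p(\cdot,z,\cdot,z)$. By the Gauss lemma, $Q_p=\frac12\mathrm{Lie}_Xk-(1-\kappa\bar f)k$. Hence
$$\|Q_p\|_{C^j(U_3)}\le C_jb,\qquad Q_p=-\tfrac13Z_p(\cdot,z,\cdot,z)+O(b|z|^3).\tag{12}$$

**Lemma 4.** For $p\in U_1$ and $\phi\in C_c^\infty(U_2)$,
$$\Big|\int\big(\mu(y-p,y-p)+|Q_p|^2\big)\phi\,dy\Big|\le C\int\big(|\phi|+|y-p||\partial\phi|\big)d\sigma_p+C\delta\theta\|\phi\|_{C^4}.$$

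*Proof.* Put $v=f-\bar f$. By (9), $|v|\le C\delta\ell$ on $U_3$. Also $|df|\le C\Lambda_0^{1/2}$. In Steps 1 and 2 every integrand is therefore bounded by $C\Lambda_0^{n+2}$, times $\|\psi\|_{C^1}$ in Step 2. By (8), the set $\mathcal B$ contributes only $O(\delta^2)$. Off $\mathcal B$ we have $|h|\le C\delta\ell$ and $|df|\le C$.

*Step 1: an energy estimate.* Take a cutoff $\zeta$ supported in $U_3$ and equal to $1$ on $U_2$. Let $\psi=\zeta^2v$. Then
$$|\Phi(g(0),f;\psi)|\le C\epsilon\,\delta\ell,\qquad |\Phi(\bar g,\bar f;\psi)|\le Cb\,\delta\ell .$$
Off $\mathcal B$, the two integrands, taken with respect to $dV_1$, differ by $\langle dv,d\psi\rangle_{\bar g}+O(\delta\ell)(|\psi|+|d\psi|)$. Since $b\le\delta^{1/2}$, we obtain
$$\int\zeta^2|dv|^2\le C\delta^{3/2}\ell+C\delta\ell\int\zeta|dv| .$$
Hence $\int_{U_2}|dv|^2\le C\delta^{5/4}$.

*Step 2: linearization of $P$ and $\Sigma$.* Let $P'$ and $\Sigma'$ be the linearizations at $(\bar g,\bar f)$, applied to $(h,v)$. Since $P$ vanishes for both pairs, $|P'|\le C(|h|^2+|dv|^2+v^2)$ off $\mathcal B$. So
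$$\|P'\|_{L^1(U_2)}\le C\delta^{5/4}.\tag{13}$$

Now let $\psi\in C_c^\infty(U_2)$. The linearization of $\Phi(\cdot,\cdot;\psi)$ is $\int(\Sigma'+\frac12\bar\Sigma\operatorname{tr}h)\psi\,dV_1$. Its Taylor remainder obeys the same quadratic bound, multiplied by $\|\psi\|_{C^1}$. Also $\|\bar\Sigma\operatorname{tr}h\|_{L^1}\le Cb\delta\ell$. Thus
$$\int(\bar\Sigma+\Sigma')\psi\,dV_1=\int\psi\,d\sigma_p+O(\delta^{5/4}\|\psi\|_{C^1}).\tag{14}$$

*Step 3: the linearized Bochner formula.* Add (10) at $(\bar g,\bar f)$ to its linearization there. With $\mathcal T=1-\kappa\bar f+\nabla_X$, this gives
$$\mu(X,X)+|Q_p|^2=\tfrac12\bar\Delta P'+\mathcal T(\bar\Sigma+\Sigma')+\mathcal R(h,v).$$
Here $\mathcal R$ is a linear differential operator of order at most two. Each of its coefficients contains a factor $E(1)$, $Q_p$, $\bar\Sigma$ or $d\bar\Sigma$, and so is $O(b)$ in $C^2$. The linearized identity is an identity between linear operators with smooth coefficients. It therefore holds in the sense of distributions for our Lipschitz function $v$.

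Test the identity against $\phi\,dy=\tilde\phi\,dV_1$.

- The $P'$ term is controlled by (13).
- The $\mathcal T$ term is controlled by (14) with $\psi=\mathcal T^*\tilde\phi$. Here $|\mathcal T^*\tilde\phi|\le C(|\phi|+|y-p||\partial\phi|)$.
- After integration by parts, the $\mathcal R$ term is at most $Cb\delta\ell\|\phi\|_{C^2}$.

Finally, $X=y-p+O(\theta^2)$ in $C^4$, by (5). By Lemma 3, replacing $X$ by $y-p$ costs at most $C\delta\theta\|\phi\|_{C^4}$. ∎

**Lemma 5 (three-point estimate).** Let $\delta^{1/4}\le\lambda\le1/4$, let $0\le\beta\le1$, and let $e\in\mathbb R^n$ with $|e|\le2$. Put $p_0=0$, and suppose $|p_{\pm1}\mp\lambda e|\le\beta\lambda$. Then
$$\lambda^2|E(0,2\lambda^2)(e,e)|\le C\sum_{j=-1}^1w(\Pi p_j,\lambda\sqrt{t_0})+C\delta\lambda^4+C\delta\lambda^{-n-4}(\theta+\beta).$$

*Proof.* Let $G$ be the Euclidean heat kernel. Let $\chi$ be a cutoff supported in $U_2$ and equal to $1$ on $U_1$. Put
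$$t_1=\delta^{1/2},\qquad \phi_t=\chi\,G(\cdot,2\lambda^2-t),\qquad \phi=\phi_{t_1}.$$
By (1), (5) and (7), for $t\ge t_1$,
$$(\partial_t-\Delta_{\rm euc})E=\mathcal DE+O(\delta^2\ell\,t^{-2}).$$
Here $\mathcal D=\bar\Delta-\Delta_{\rm euc}+2\mathrm{Rm}(\bar g)$ has coefficients that are $O(\theta^2)$ in $C^6$. Componentwise,
$$E(0,2\lambda^2)-\int E(t_1)\phi\,dy=\int_{t_1}^{2\lambda^2}\!\!\int\Big[\phi_t(\partial_t-\Delta_{\rm euc})E+E\,(\partial_t+\Delta_{\rm euc})\phi_t\Big]dy\,dt .$$
We bound the three contributions on the right.

- The function $(\partial_t+\Delta_{\rm euc})\phi_t$ vanishes on $U_1$ and is bounded in $C^4$. By Lemma 3, its term is $O(\delta\lambda^2)$.
- The quadratic error contributes $O(\delta^2\ell/t_1)=O(\delta^{5/4})$.
- For the $\mathcal D$ term, use Lemma 3 when $t\le\lambda^2$ and (7) when $t\ge\lambda^2$. It contributes $O(\delta\theta\lambda^{-n-4})$.

Using Lemma 3 once more, we obtain
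$$\Big|E(0,2\lambda^2)-\int\mu\,\phi\,dy\Big|\le C\delta\lambda^2+C\delta\theta\lambda^{-n-4}.\tag{15}$$

Now apply Lemma 4 at each $p_j$ with this $\phi$. By (9), $d_0(p_j,y)\le2|y|+7\lambda$. Hence
$$|\phi|+|y-p_j||\partial\phi|\le C\lambda^{-n}e^{-d_0(p_j,y)/\lambda}.$$
By (11), the $\sigma_{p_j}$ term is at most $Cw(\Pi p_j,\lambda\sqrt{t_0})$. By (12), $\int|Q_{p_j}|^2\phi\le Cb^2\lambda^4$. Finally,
$$(y-p_1)^{\otimes2}+(y-p_{-1})^{\otimes2}-2y^{\otimes2}=2\lambda^2e\otimes e+O(\beta)\quad\text{in }C^4(U_2).$$
So $\lambda^2\big|\int\mu(e,e)\phi\big|$ obeys the asserted bound, and (15) finishes the proof. ∎

**Proposition 6.** If $\alpha=\alpha(n)$ is small enough, then $a+b^2\le C\epsilon$.

*Proof.* We first bound $b$. If $b>0$, take the chart at a point and time where $t|Z|=b$. An algebraic curvature tensor is determined by its sectional curvatures. So (12) gives $\int|Q_0|^2\phi\ge b^2/C$ for a fixed radial bump function $\phi$ of small support. Lemmas 3 and 4 then give
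$$b^2\le C(a+\epsilon+\alpha^{1/4}\delta).$$

To bound $a$, apply Lemma 5 with $\beta=0$ in every chart at time $t_0$, and use (4). On $M$ this gives
$$t_0\sup|E(\cdot,2\lambda^2t_0)|\le C\big(\lambda^{-2}\epsilon+\lambda^2\delta+\lambda^{-n-6}\alpha^{1/4}\delta\big).$$
By (1), $(\partial_t-\Delta)|E|^2\le C\alpha t^{-1}|E|^2$. The maximum principle gives $\sup|E(\cdot,t_0)|\le\lambda^{-1}\sup|E(\cdot,2\lambda^2t_0)|$. Since $t_0$ is arbitrary, this bounds $a$.

Combining the two bounds,
$$\delta\le C\big(\lambda^{-3}\epsilon+\lambda\delta+\lambda^{-n-7}\alpha^{1/4}\delta\big).$$
First choose $\lambda=\lambda(n)\le1/4$ with $C\lambda\le1/4$. Then choose $\alpha$ so that $\delta^{1/4}\le\lambda$ and $C\lambda^{-n-7}\alpha^{1/4}\le1/4$. This gives $\delta\le C\epsilon$. ∎

## 5. Proof of Theorem C

Fix $\alpha$ as above. Let $T\le\alpha$ be maximal such that the flow exists and satisfies $t|Z|\le\alpha$ up to time $T$. For small $\epsilon_0$, Proposition 6 improves this bound to $t|Z|\le C\sqrt\epsilon\le\alpha/2$. Hence $T=\alpha$ and $\delta\le C\epsilon$. This proves existence and both curvature bounds.

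For the distance bound it suffices to show
$$|d_T-d_0|\le C\delta(d_0+1)\quad\text{on }M.\tag{16}$$
The estimate at an earlier time $t$ then follows by replacing $\rho$ with $\sqrt{t/\alpha}$.

**From time $0$ to time $sT$.** Cut a minimizing geodesic of $g(0)$ or $g(sT)$ into pieces of length at most $\sqrt T$. Lift each piece to the chart at time $T$ centred at its initial point. By (9), the lift stays in $U_2$. Applying (9) to its endpoints and summing gives
$$|d_0-d_{sT}|\le C\delta^2(d_0+1).$$

**From time $sT$ to time $T$.** On $[sT,T]$ all the metrics agree up to a factor $1+C\delta\ell$. Let $\gamma:[0,l]\to M$ be a unit speed minimizing geodesic for $g(t')$, where $t'\in\{sT,T\}$. We claim that
$$\int_{sT}^T\int_0^l|E(t)(\dot\gamma,\dot\gamma)|\,du\,dt\le C\delta(l+1).\tag{17}$$
Given the claim, the length of $\gamma$ changes by at most $C\delta(l+1)$ on $[sT,T]$. The two choices of $t'$ then give (16).

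To prove (17), put $r_t=\sqrt{t/2}$ and fix a small $c_1(n)>0$. We may assume $\delta\le c_1$. The bound $|E|\le\delta/t$ handles the region $t\ge c_1$. It also handles the region where $u$ is within $r_t$ of an endpoint.

For the remaining $(u,t)$, put
$$\eta=\frac1{4n+20},\qquad \lambda=(\delta+t)^\eta,\qquad t_0=\frac t{2\lambda^2}.$$
If $c_1$ is small, then $\delta^{1/4}\le\lambda\le1/4$ and $t\le t_0\le(\delta+t)^{1/2}\le T$. In particular, $\theta\le2\lambda^{n+5}$.

Work in the chart at $(\gamma(u),t_0)$. Let $\xi(r)$ be the lift of $\gamma(u+\sqrt{t_0}\,r)$ with $\xi(0)=0$, for $|r|\le\lambda$. Put $e=\dot\xi(0)$. The curve $\xi$ is a unit speed minimizing geodesic for $g'=t_0^{-1}\Pi^*g(t')$.

By (5), $|g'-g_{\rm euc}|\le C(\delta\ell+\theta^2r^2)$ on $U_{2|r|}$. So the Euclidean distances between $0$, $\xi(r/2)$ and $\xi(r)$ equal $|r|/2$, $|r|/2$ and $|r|$, up to this relative error. The parallelogram law gives
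$$\Big|\frac{\xi(r)}r-\frac{\xi(r/2)}{r/2}\Big|\le C\big(\sqrt{\delta\ell}+\theta|r|\big).$$
By (2), the Christoffel symbols of $g'$ are at most $Cs^{-1/2}$. Hence $|\xi(r)/r-e|\le Cs^{1/2}$ for $|r|\le s$. Summing over the $O(\ell)$ dyadic scales between $s$ and $\lambda$ gives
$$|\xi(\pm\lambda)\mp\lambda e|\le C\lambda(\delta^{1/2}\ell^{3/2}+\theta)\le C\theta\lambda .$$

So Lemma 5 applies with $p_j=\xi(j\lambda)$ and $\beta=C\theta$. Written on $M$, it says
$$t\,|E(t)(\dot\gamma(u),\dot\gamma(u))|\le C\sum_{j=-1}^1w\big(\gamma(u+jr_t),r_t\big)+C\delta(\delta+t)^\eta .$$
Integrate against $du\,dt/t$. After translating $u$ for each fixed $t$, Fubini's theorem and (4) bound the first term by $C\epsilon l$. The second term contributes at most $C\delta l(1+\delta^\eta\ell)\le C\delta l$. This proves (17), and with it Theorem C. ∎

## 6. From pinched curvature to constant curvature

In this section $\kappa=H$. In the next statement the displacement is controlled by $E$, and not by the larger quantity $Z$.

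**Proposition 7.** Let $H=\pm1$. There are $b_0,C>0$, depending on $n$ and $D$, with the following property. Suppose $(M,g)$ is closed, $\operatorname{diam}M\le D$ and $|Z|\le b_0$. Then $M$ has a metric $g_H$ of constant curvature $H$ with
$$e^{-Ca_0}g\le g_H\le e^{Ca_0}g,\qquad a_0=\sup|E| .$$

*Proof.* First let $n=2$ and $H=1$. By Gauss–Bonnet, a rescaling by $1+O(a_0)$ gives the universal cover area $4\pi$. By [KS, Theorem 3.1], a sphere of area $4\pi$ has a centred uniformization, unique up to isometries of $S^2$. If its Gauss curvature is $1+O(a_0)$, the same theorem says that the conformal factor is $1+O(a_0)$. By uniqueness, the round metric descends to $M$.

In all other cases, run the volume-normalized flow $\partial_tg=-2F$. Here $F=\mathrm{Ric}-\frac rng$, and $r$ is the mean scalar curvature. In an evolving orthonormal frame,
$$\partial_tF=\Delta F+2\mathrm{Rm}(F)-\frac{r'}ng,\qquad r'=\frac1{\operatorname{vol}M}\int\big(2|F|^2-(\operatorname{tr}F)^2\big).$$
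We also have $\int\operatorname{tr}F=0$ and $\mathrm{Rm}(F)=H((\operatorname{tr}F)g-F)+Z*F$.

Fix a small $b_1(n)$. Consider the maximal time interval on which $|Z|\le b_1$ and $\frac12g\le g(t)\le2g$. For $t\le1$, the maximum principle gives $|Z|\le Cb_0$ and $|F|\le Ca_0$. We claim that, on the whole interval,
$$|F|\le Ca_0e^{-t/2}.\tag{18}$$

*The case $H=1$, $n\ge3$.* The traceless part $F^\circ$ satisfies a homogeneous linear parabolic equation, and
$$(\partial_t-\Delta)|F^\circ|^2\le(-4+Cb_1)|F^\circ|^2 .$$
The maximum principle and the Bernstein estimates give $|F^\circ|+|\nabla F^\circ|\le Ca_0e^{-t}$ for $t\ge1$. The Bianchi identity gives $d\operatorname{tr}F=\frac{2n}{n-2}\operatorname{div}F^\circ$. Since $\operatorname{tr}F$ has mean zero and the diameter is bounded, (18) follows.

*The case $H=-1$.* Integration by parts gives Koiso's inequality
$$0\le\int\Big(\tfrac12|\nabla_iF_{jk}-\nabla_jF_{ik}|^2+|\operatorname{div}F|^2\Big)\le\int\Big(|\nabla F|^2-(n-Cb_1)|F|^2+(\operatorname{tr}F)^2\Big).$$
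Therefore
$$\frac d{dt}\int|F|^2\le\int\Big(-2(n-2)|F|^2-2(\operatorname{tr}F)^2+Cb_1|F|^2\Big)\le-\int|F|^2 .$$
For $n=2$, the last step uses $(\operatorname{tr}F)^2=2|F|^2$.

By the Margulis–Heintze theorem (see [BGS]), a closed manifold with $-2\le\sec<0$ has volume at least $v(n)>0$. With the diameter bound, this bounds the injectivity radius from below. Interior parabolic estimates now turn the $L^2$ decay into (18).

*Conclusion.* In both cases, interior estimates give $|\nabla^kF|\le C_ka_0e^{-t/2}$ for $t\ge1$. We also have $|\partial_tZ|\le C(|\nabla^2F|+|F|)$ and $a_0\le Cb_0$. So, throughout the interval,
$$|Z|\le Cb_0,\qquad e^{-Ca_0}g\le g(t)\le e^{Ca_0}g,\qquad |r-n(n-1)H|\le Ca_0 .$$
For small $b_0$ the interval is therefore $[0,\infty)$, and the flow converges smoothly to an Einstein metric. After a rescaling by $1+O(a_0)$, the limit $g_H$ has $\mathrm{Ric}=(n-1)H$ and $|Z|\le Cb_0$.

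It remains to see that $g_H$ has constant curvature. This is automatic for $n\le3$. For $H=1$ it follows from Tachibana's theorem [Ta]: a closed Einstein manifold with positive curvature operator has constant curvature.

For $H=-1$ and $n\ge4$, suppose it fails along a sequence with $b_0\to0$. These Einstein metrics have uniformly bounded geometry and diameter. Modulo diffeomorphisms, a subsequence converges smoothly to a closed hyperbolic manifold. By Koiso's theorem [Be, Chapter 12], a negatively curved Einstein metric in dimension at least $3$ is isolated among Einstein metrics, modulo diffeomorphisms and scaling. This is a contradiction. ∎

**Proof of Theorem A.** For $H=1$, Myers' theorem lets us take $D=\pi$. Apply Theorem C with $\kappa=H$, and put $T=\alpha\rho^2$. Then $g(T)$ has diameter at most $2D$ and satisfies
$$|E|\le C\epsilon/\rho^2,\qquad |Z|\le C\sqrt\epsilon/\rho^2\le C\sqrt c .$$
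If $n\le3$, then $|Z|\le C|E|$, so $\epsilon\le c\rho^2$ already makes $Z$ small.

Let $H=0$. For small $c$, Gromov's almost flat theorem [G] shows that $M$ is finitely covered by a nilmanifold. So its universal cover is contractible. By Cheeger–Gromoll [CG], the universal cover of $(M,g)$ is the Riemannian product of a Euclidean space and a closed manifold. The closed factor is contractible, so it is a point. Hence $g$ is flat.

Let $H=\pm1$. Proposition 7, applied to $g(T)$, gives $g_H$ with $|\log(d_{g_H}/d_T)|\le C\epsilon/\rho^2$. Together with the distance bound of Theorem C, this gives $|d_g-d_{g_H}|\le C\epsilon/\rho^2$.

For distinct $x,y$, put $t=\min\{T,d_g(x,y)^2\}$. At this pair of points, Theorem C gives
$$|\log(d_t/d_g)|\le C\epsilon,\qquad |\log(d_T/d_t)|\le C\epsilon\log(T/t).$$
Adding the three logarithmic bounds proves the second estimate. ∎

**Proof of Corollary B.** By Bishop–Gromov, $\operatorname{vol}B(x^*,1)\ge\operatorname{vol}B(x,1)\ge(1-\epsilon)V_1(1)$. Bishop's inequality on the universal cover shows that $M$ is simply connected when $\epsilon<1/2$. Now apply Theorem A with $H=\rho=1$. ∎
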